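# Fitting a Sobolev function to data for every p > n/m

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fefferman, Israel and Luli compute a bounded linear extension operator and a formula for the trace norm of $L^{m,p}(\mathbb R^n)$ on a finite set, assuming $p>n$. We replace this assumption by the necessary condition $p>n/m$, and we allow arbitrary tolerances in the data. For $N$ points, our algorithm uses one-time work $O(N^{1+\varepsilon})$ and query work $O(\log N)$. As a consequence, every subset of $\mathbb R^n$ has a bounded linear extension operator in this range.

## 1. Introduction

Fix $m\ge1$, $n\ge2$ and $1<p<\infty$ with $p>n/m$. Let $X=L^{m,p}(\mathbb R^n)$, with seminorm $\|F\|_X=\|\nabla^mF\|_{L^p}$. For $1<p\le n/m$, functions in this space have no point values, so the range cannot be enlarged within $1<p<\infty$.

For a finite set $E\subset\mathbb R^n$, weights $\mu:E\to(0,\infty]$ and data $f\in\mathbb R^E$, put
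$$\mathcal E(F,f)=\Big(\|F\|_X^p+\sum_{x\in E}\mu(x)|F(x)-f(x)|^p\Big)^{1/p},\qquad \|f\|_E=\inf_{F\in X}\mathcal E(F,f).$$
Here $\infty\cdot0=0$. The case $\mu\equiv\infty$ is exact interpolation, and then $\|f\|_E$ is the trace seminorm.

### Previous results

For $p>n$, bounded linear extension operators were constructed by Shvartsman [Sh1] when $m=1$, by Israel [Is] and Shvartsman [Sh2] when $m=n=2$, and by Fefferman, Israel and Luli [FIL1] in general. The main theorem of [FIL2] computes such an operator, together with a trace norm formula having $O(N)$ terms. It uses one-time work $O(N\log N)$, storage $O(N)$ and query work $O(\log N)$. Drake [Dr] proved that near-optimal linear operators exist for general weights, again for $p>n$.

The range $n/m<p\le n$ is the first open problem listed in [FIL2], and an algorithm for general weights is the third. When $p=2$, existence follows by orthogonal projection. For $L^{2,p}(\mathbb R^2)$ with $1<p<2$, special sets were treated by Drake, Fefferman, Ren and Skorobogatova [DFRS], and by Carruth and Israel [CI1, CI2], building on work of Fefferman and Klartag [FK] on trees.

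The recent preprint [Pl] treats extension and trace in the plane. We have seen only excerpts of it, so we claim no priority for existence statements when $n=2$. We use nothing from it.

### New results

We use the infinite-precision model of [FIL2]: real arithmetic, comparison, $\exp$, $\log$ and integer part each cost one operation. Constants $C,c$ depend only on $m,n,p$ unless stated otherwise.

**Theorem 1.** Fix $\varepsilon>0$. Given $E$ with $N\ge2$ points and weights $\mu$, an algorithm using at most $C_\varepsilon N^{1+\varepsilon}$ operations and memory cells produces a linear map $T:\mathbb R^E\to X$ and at most $C_\varepsilon N$ linear functionals $\xi_l,u_l$ on $\mathbb R^E$ with these properties.

1. $\mathcal E(Tf,f)\le C_\varepsilon\|f\|_E$ for all $f$.
2. $C_\varepsilon^{-1}\|f\|_E^p\le\sum_l|\xi_l(f)|^p\le C_\varepsilon\|f\|_E^p$ for all $f$.
3. Given $f$, all the numbers $\xi_l(f)$ and $u_l(f)$ can be evaluated in $C_\varepsilon N^{1+\varepsilon}$ operations.
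4. Given $x\in\mathbb R^n$, the algorithm takes $C_\varepsilon\log N$ operations to express each $\partial^\alpha Tf(x)$, $|\alpha|\le m$, as a linear combination of at most $C_\varepsilon$ of the numbers $f(y)$ and $u_l(f)$.

**Theorem 2.** For every $E\subset\mathbb R^n$ there is a linear extension operator from the trace space $X|_E$ to $X$ of norm at most $C$. The same holds for $W^{m,p}(\mathbb R^n)$.

To our knowledge, Theorem 2 is new whenever $n\ge3$, $p\le n$ and $p\ne2$, even for finite sets. We also know of no earlier almost linear algorithm for $p\le n$, or for general weights and any $p$.

For exact interpolation with $p>n$, the algorithm of [FIL2] remains faster and uses less storage, and its "assists" (our $u_l$) are sparser. We do not reach $N\log N$, and we do not treat finite precision.

The analytic core is the following statement. Throughout, $Z$ is a finite-dimensional normed space, $Y\subset Z$ is a subspace, and $q:Z\to\bar Z=Z/Y$ is the quotient map. **No constant depends on $Y$ or $Z$.**

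**Theorem 3.** For every $F\in L^{m,p}(\mathbb R^n;Z)$ there is $F'\in L^{m,p}(\mathbb R^n;Y)$ with
$$\|F'\|_X\le C\|F\|_X,\qquad \|F'(x)-F(x)\|\le C\operatorname{dist}(F(x),Y)\quad\text{for all }x.$$

Sections 2 and 3 prove Theorem 3 through a weighted supremum-norm problem whose weight depends on $F$. Section 4 uses a minimax argument to turn such statements into computable linear maps. Sections 5–7 deduce Theorems 1 and 2.

Several ideas are borrowed. The induction on sets of multi-indices descends from Fefferman [F], and the dimension reduction resembles that for Lipschitz selections [FS]. We use versions of Weierstrass–Hironaka division and of Maz'ya's smooth truncation. The minimax step is in the spirit of [Pi] and [ER]. Clusters and halos come from [FIL1], and portals from [Ar].

### Conventions and standard facts

We use the supremum norm on $\mathbb R^n$, so the ball $B(x,t)$ is a cube. The side length of a cube $Q$ is $\delta_Q$.

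**Sobolev–Poincaré inequality.** If $p_0>\max(1,n/m)$, then for each cube $Q$ and each $Z$-valued $F$ there is a polynomial $P$ of degree less than $m$ with
$$\delta_Q^{n/p_0}\sup_Q\|F-P\|+\sum_{k\le m}\delta_Q^k\|\nabla^k(F-P)\|_{L^{p_0}(Q)}\le C_{p_0}\delta_Q^m\|\nabla^mF\|_{L^{p_0}(Q)}.\tag{1.1}$$
This follows from Sobolev's integral representation, so the constant is independent of $Z$. If $F$ vanishes on an $m\times\dots\times m$ grid in $Q$ of spacing comparable to $\delta_Q$, one may take $P=0$.

**Compactness.** A sequence that is bounded in $X$ and locally uniformly bounded is precompact for locally uniform convergence, and $\|\cdot\|_X$ is lower semicontinuous for this convergence. If a sequence is bounded in $X$ and on a finite set $A$, it becomes locally uniformly bounded after we subtract polynomials of degree less than $m$ vanishing on $A$. These polynomials can be chosen linearly. In particular, the infimum defining $\|f\|_E$ is attained.

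## 2. A weighted lifting theorem

### 2.1 Chains

Fix $J\ge0$ and put $\delta_j=2^{-j}$. Fix positive functions $e,\omega_0,\dots,\omega_J$ on $\mathbb R^n$ such that
$$2^{-m}\omega_{j-1}(x)\le\omega_j(x)\le\omega_{j-1}(x),\qquad \omega_j(y)\le(1+|x-y|/\delta_j)^n\omega_j(x).\tag{2.1}$$
No constant depends on these choices. We say that $y$ is *near* $x$ at level $j$ if $|x-y|\le100\delta_j$.

Let $\mathcal M=\{\beta:|\beta|\le m\}$ and $D=\#\mathcal M$. Let $\prec$ be the graded lexicographic order, which refines degree and is compatible with addition. Let $\mathcal P$ be the polynomials of degree at most $m$, and let $\mathcal J_xh$ be the Taylor polynomial of $h$ of degree $m$ at $x$. For smooth scalar or vector-valued $h$, put
$$[h]^\beta_{j,x}=\delta_j^{|\beta|}\|\partial^\beta h(x)\|/\beta!,\qquad |h|_{j,x}=\sum_{|\beta|\le m+1}[h]^\beta_{j,x}.$$
The seminorm $|\cdot|_{j,x}$ is submultiplicative and decreases as $j$ grows. For $P\in\mathcal P$ and $y$ near $x$, we have $|P|_{j,y}\le C|P|_{j,x}$.

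A *chain* is a sequence $H=(H_0,\dots,H_J)$ of smooth functions. Set $H_{-1}=0$ and $\Delta H_j=H_j-H_{j-1}$. Let $\|H\|_\omega$ be the least number such that, for all $j$ and $x$,
$$|\Delta H_j|_{j,x}\le\|H\|_\omega\,\omega_j(x),\qquad \|H_J(x)\|\le\|H\|_\omega\,e(x).$$
Chains are multiplied termwise, so
$$\Delta(bH)_j=(\Delta b_j)H_j+b_{j-1}\Delta H_j.\tag{2.2}$$

**Theorem 4.** For every $\bar Z$-valued chain $G$ with $\|G\|_\omega\le1$ there is a $Z$-valued chain $H$ with $\|H\|_\omega\le C$ and $|G_j-qH_j|_{j,x}\le C\omega_j(x)$ for all $j,x$.

We first record three estimates for a chain with $\|H\|_\omega\le1$. Summing the increments and using (2.1) gives
$$\sum_{|\beta|=m+1}[H_j]^\beta_{j,x}\le\sum_{k\le j}2^{-(m+1)(j-k)}\omega_k(x)\le2\omega_j(x).\tag{2.3}$$
By Taylor's theorem, for $\alpha\in\mathcal M$ and $y$ near $x$,
$$\big|[H_j]^\alpha_{j,y}-[H_j]^\alpha_{j,x}\big|\le C\Big(\omega_j(x)+\sum_{\beta\in\mathcal M,\ \beta\succ\alpha}[H_j]^\beta_{j,x}\Big).\tag{2.4}$$
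Directly from the definition,
$$\big|[H_j]^\beta_{j,x}-2^{-|\beta|}[H_{j-1}]^\beta_{j-1,x}\big|\le\omega_j(x).\tag{2.5}$$
Thus $\omega_j(x)+|H_j|_{j,x}$ is *slowly varying*: it changes by a bounded factor when $x$ is replaced by a nearby point or $j$ by $j-1$.

We write $h\equiv h'$ at $(j,x)$ if $|\mathcal J_x(h-h')|_{j,x}\le C\omega_j(x)$.

Fix a nonnegative $\vartheta\in C_c^\infty((-1,1)^n)$ whose integer translates sum to $1$. Put $\vartheta_{j,z}(x)=\vartheta((x-z)/\delta_j)$ for $z\in\delta_j\mathbb Z^n$.

A *region with top $j_0$* is a set $\mathcal T\subset\{j_0,\dots,J\}\times\mathbb R^n$ such that $(j,x)\in\mathcal T$ implies $(k,x)\in\mathcal T$ for $j_0\le k\le j$. No regularity in $x$ is required. A chain *starts at $j_0$* if it vanishes for $j<j_0$.

The region $\mathcal T$ is *$A$-liftable* if the following holds. For every $\bar Z$-valued chain $G$ starting at $j_0$ with $\|G\|_\omega\le1$, there is a $Z$-valued chain $H$ starting at $j_0$ with
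$$\|H\|_\omega\le A,\qquad |G_j-qH_j|_{j,x}\le A\omega_j(x)\ \text{ on }\mathcal T.$$

The plan is to divide $G$ by scalar chains that are large on $\mathcal T$, which we call pivots. The multiples of the pivots lift easily. We cut the remainder into thin bands, and on each band we find one more pivot. There can be at most $D$ pivots, so the process ends.

### 2.2 Division by pivots

Let $\mathcal T$ have top $j_0$. A *$(K,\nu)$-system of length $s$* on $\mathcal T$ consists of scalar chains $\varphi^1,\dots,\varphi^s$ with $\|\varphi^i\|_\omega\le1$, and distinct $\alpha_1,\dots,\alpha_s\in\mathcal M$, such that for all $(j,x)\in\mathcal T$,
$$0<|\varphi^i_j|_{j,x}\le K[\varphi^i_j]^{\alpha_i}_{j,x},\qquad
\sum_{\beta\in\mathcal M,\ \beta\succ\alpha_i}[\varphi^i_j]^\beta_{j,x}\le\nu[\varphi^i_j]^{\alpha_i}_{j,x},\qquad
\sum_{k=j_0}^j\frac{\omega_k(x)}{|\varphi^i_k|_{k,x}}\le1.\tag{2.6}$$
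Put $\mathcal A=\mathcal M\cap\bigcup_i(\alpha_i+\mathbb N_0^n)$ and $W_0=\{P\in\mathcal P:\partial^\beta P=0\text{ for all }\beta\in\mathcal A\}$.

**Lemma 5.** For each $K\ge1$ there is $\nu_*(K)>0$ such that the following holds, with constants depending on $K$. Suppose $\mathcal T$ carries a $(K,\nu_*(K))$-system. Then for $(j,x)\in\mathcal T$ there are linear projections $\Pi_{j,x}$ of $\mathcal P$ onto $W_0$, bounded by $C$ in $|\cdot|_{j,x}$, with these properties.

(a) Every vector-valued chain $G$ starting at $j_0$ with $\|G\|_\omega\le1$ has a *remainder* $\mathcal RG$. This is a chain starting at $j_0$ with $\|\mathcal RG\|_\omega\le C$ and
$$(\mathcal RG)_j\equiv\Pi_{j,x}\mathcal J_xG_j\quad\text{at every }(j,x)\in\mathcal T.$$

(b) If $G$ is $\bar Z$-valued, then $G-\mathcal RG=qH$ for a chain $H$ starting at $j_0$ with $\|H\|_\omega\le C$.

*Proof.* **Pointwise division.** For $i\ge1$, let $W_i$ be the span of the monomials $y^\gamma$ with
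$$\alpha_i+\gamma\in\mathcal M\setminus\bigcup_{l<i}(\alpha_l+\mathbb N_0^n).$$
Each $W_i$, $0\le i\le s$, is closed under differentiation and hence translation invariant. Define $L_{j,x}:\bigoplus_{i=0}^sW_i\to\mathcal P$ by
$$L_{j,x}c=c_0+\sum_{i\ge1}\mathcal J_x(c_i\varphi^i_j).$$

Use the bases $((y-x)/\delta_j)^\gamma$. For $i\ge1$, divide the basis vectors of $W_i$ by $\delta_j^{|\alpha_i|}\partial^{\alpha_i}\varphi^i_j(x)/\alpha_i!$ and index them by $\alpha_i+\gamma$. The matrix of $L_{j,x}$ is then indexed by $\mathcal M\times\mathcal M$. By (2.6) it has unit diagonal, entries at most $K$ on one side of the diagonal, and entries at most $\nu$ on the other. For $\nu\le\nu_*(K)$ it therefore has a bounded inverse.

Put $a_i(j,x)=\omega_j(x)/(\omega_j(x)+|\varphi^i_j|_{j,x})$, a slowly varying function. Since $|\varphi_j^i|_{j,x}\ge\omega_j(x)$ on $\mathcal T$, we obtain, also for vector-valued $c$,
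$$|c_0|_{j,x}+\sum_{i\ge1}\frac{\omega_j(x)}{a_i(j,x)}|c_i|_{j,x}\le C|L_{j,x}c|_{j,x}.\tag{2.7}$$
Let $\Pi_{j,x}P=(L_{j,x}^{-1}P)_0$. Put $c^{j,x}=L_{j,x}^{-1}\mathcal J_xG_j$ on $\mathcal T$, and $c^{j_0-1,x}=0$. From now on $i\ge1$.

**Changing the level.** We have
$$L_{j,x}(c^{j,x}-c^{j-1,x})=\mathcal J_x\Big(\Delta G_j-\sum_ic_i^{j-1,x}\Delta\varphi^i_j\Big).$$
By (2.7), the quantity $1+\sum_i|c_i^{j,x}|_{j,x}$ grows by a factor of at most $1+C\sum_ia_i(j,x)$ at step $j$. The last condition in (2.6) bounds the product of these factors. Hence on $\mathcal T$,
$$|c_i^{j,x}|_{j,x}\le C,\qquad |c_i^{j,x}-c_i^{j-1,x}|_{j,x}\le Ca_i(j,x).\tag{2.8}$$

**Changing the point.** Fix $(j,x)\in\mathcal T$ and put $h=G_j-c_0^{j,x}-\sum_ic_i^{j,x}\varphi^i_j$. Then $\mathcal J_xh=0$. Write
$$c_i^{j,x}\varphi^i_j=\sum_{k=j_0}^j\Big((c_i^{k,x}-c_i^{k-1,x})\varphi^i_k+c_i^{k-1,x}\Delta\varphi^i_k\Big).$$
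For $y$ near $x$ at level $j$, the $k$-th term has $|\cdot|_{k,y}\le C\omega_k(x)$, by (2.8). As in (2.3), it follows that $\|\nabla^{m+1}h(y)\|\le C\delta_j^{-m-1}\omega_j(x)$. Taylor's theorem then gives $|h|_{j,y}\le C\omega_j(x)$.

If also $(j,y)\in\mathcal T$, then $L_{j,y}(c^{j,y}-c^{j,x})=\mathcal J_yh$. So (2.7) gives
$$|c_i^{j,y}-c_i^{j,x}|_{j,y}\le Ca_i(j,y).\tag{2.9}$$

**Gluing.** Call $(k,z)$ *active* if $\operatorname{supp}\vartheta_{k,z}$ contains a point $x$ with $(k,x)\in\mathcal T$. Choose such an $x$ and set $P_i^{k,z}=c_i^{k,x}$. Declare every $(j_0-1,z)$ active, with $P_i^{j_0-1,z}=0$. Define chains $b^i$ starting at $j_0$ by
$$\Delta b^i_k=\sum_{(k,z),\,(k-1,z')\text{ active}}\vartheta_{k,z}\,\vartheta_{k-1,z'}\,(P_i^{k,z}-P_i^{k-1,z'}).\tag{2.10}$$
By (2.8) and (2.9), each polynomial difference has $|\cdot|_{k,y}\le Ca_i(k,y)$ on the support of its cutoff. Thus $|\Delta b^i_k|_{k,y}\le Ca_i(k,y)$ everywhere.

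Given $y$, let $k$ be the largest level, if there is one, with $y\in\operatorname{supp}\Delta b_k^i$. There is $(k,x)\in\mathcal T$ with $|x-y|\le2\delta_k$. Therefore, for every $j$,
$$|b^i_j|_{j,y}\le C\sum_{l=j_0}^ka_i(l,y)\le C\sum_{l=j_0}^ka_i(l,x)\le C.$$
With (2.2), this gives $\|b^i\varphi^i\|_\omega\le C$. Set $\mathcal RG=G-\sum_ib^i\varphi^i$.

If $(j,x)\in\mathcal T$, every cutoff of level $j_0-1,\dots,j$ whose support contains $x$ is active. So (2.10) telescopes to $b^i_j=\sum_z\vartheta_{j,z}P_i^{j,z}$ in a neighborhood of $x$. By (2.9), $|b^i_j-c_i^{j,x}|_{j,x}\le Ca_i(j,x)$. Hence $(\mathcal RG)_j\equiv c_0^{j,x}$, which proves (a).

For (b), expand each polynomial difference in (2.10) about $z$, and lift each coefficient to a vector of the same norm in $Z$. This gives chains $\tilde b^i$ with $q\tilde b^i=b^i$ and the same bounds. Take $H=\sum_i\tilde b^i\varphi^i$. ∎

### 2.3 Localization

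Let $\mathcal S'$ be a region with top $j_0$. A *piece* of $\mathcal S'$ is a set
$$\{(j,x)\in\mathcal S':j\ge k,\ |x-z|\le\delta_k\},\qquad k\ge j_0.$$
It is a region with top $k$.

**Lemma 6.** Let $\mathcal S\subset\mathcal S'$ be regions with top $j_0$. Suppose every piece of $\mathcal S'$ disjoint from $\mathcal S$ is $A$-liftable, with $A\ge1$. Let $G$ be a $\bar Z$-valued chain starting at $j_0$, with $\|G\|_\omega\le1$ and $|G_j|_{j,x}\le\omega_j(x)$ on $\mathcal S$. Then there is a chain $H$ starting at $j_0$ with $\|H\|_\omega\le CA$ and $|G_j-qH_j|_{j,x}\le CA\omega_j(x)$ on $\mathcal S'$.

*Proof.* For $k\ge j_0$, put
$$d_k(x)=\delta_k^{-1}\operatorname{dist}(x,\{y:(k,y)\in\mathcal S\})\in[0,\infty],\qquad \psi_k=\sum_{z:\,d_k(z)\le4}\vartheta_{k,z}.$$
Set $d_{j_0-1}=0$ and $\psi_{j_0-1}=1$. Then $d_k\ge2d_{k-1}$. Also $\psi_k=1$ where $d_k\le3$, and $\psi_k=0$ where $d_k\ge5$.

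Hence $\phi_{k,z}=(\psi_{k-1}-\psi_k)\vartheta_{k,z}$ is supported in $\{d_k\ge3,\ d_{k-1}\le5\}$. A point lies in this set for at most two values of $k$, so the $\phi_{k,z}$ have bounded overlap. Moreover $\psi_j+\sum_{k\le j,\,z}\phi_{k,z}=1$.

Suppose $\phi_{k,z}\ne0$. Since $d_k\ge3$ somewhere in $B(z,\delta_k)$, the piece given by $(k,z)$ is disjoint from $\mathcal S$. We also have $|G_k|_{k,y}\le C\omega_k(y)$ on $B(z,2\delta_k)$. For $k=j_0$ this holds because $G$ starts at $j_0$. For $k>j_0$ it follows from $d_{k-1}\le5$ and slow variation.

Take a cutoff $\zeta$ at scale $\delta_k$, supported in $B(z,2\delta_k)$ and equal to $1$ on $B(z,\delta_k)$. Put $G^{k,z}_j=\zeta G_j$ for $j\ge k$, and $G^{k,z}_j=0$ for $j<k$. Then $\|G^{k,z}\|_\omega\le C$. Let $H^{k,z}$ be the chain provided by liftability of the piece, and set $H=\sum\phi_{k,z}H^{k,z}$.

Each $H^{k,z}$ starts at $k$, so $\|H\|_\omega\le CA$. Finally,
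$$G_j-qH_j=\psi_jG_j+\sum_{k\le j,\,z}\phi_{k,z}(G^{k,z}_j-qH^{k,z}_j).$$
The first term has $|\cdot|_{j,x}\le C\omega_j(x)$ everywhere, by slow variation. The sum has $|\cdot|_{j,x}\le CA\omega_j(x)$ on $\mathcal S'$. ∎

### 2.4 The induction

Theorem 4 is the case $s=0$, $j_0=0$ of the next statement.

**Proposition 7.** For all $s\ge0$ and $K\ge1$ there are $\nu_s(K)>0$ and $A_s(K)<\infty$ such that every region carrying a $(K,\nu_s(K))$-system of length $s$ is $A_s(K)$-liftable.

*Proof.* There are no systems of length greater than $D$. We use downward induction on $s$.

Put $\lambda_1=1/2$. For $l=1,\dots,D$ in turn, put $K_l=\max(K,8/\lambda_l)$ and choose $\lambda_{l+1}>0$ so that $\lambda_{l+1}/\lambda_l$ is less than both $\nu_{s+1}(K_l)/8$ and a small constant depending on $m,n$. Set
$$\nu_s(K)=\min\{\nu_*(K),\nu_{s+1}(K_1),\dots,\nu_{s+1}(K_D)\},\qquad \eta=c\lambda_{D+1},$$
with $c=c(m,n)$ small. Let $\mathcal T$, with top $j_0$, carry a $(K,\nu_s(K))$-system of length $s$. Below, $C$ may depend on $s$ and $K$, while $C_0$ depends only on $m,n$.

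**Step 1: the size of remainders.** Let $\mathcal U$ be the set of scalar chains $U$ such that $\|U\|_\omega\le1$ and $[U_j]^\beta_{j,x}\le\omega_j(x)$ for $\beta\in\mathcal A$ and $(j,x)\in\mathcal T$. For all $j,x$ define
$$r_\beta(j,x)=\sup_{U\in\mathcal U}[U_j]^\beta_{j,x},\qquad r=\sum_{\beta\in\mathcal M}r_\beta,\qquad a(j,x)=\frac{\omega_j(x)}{\omega_j(x)+r(j,x)}.$$
Taking suprema shows that the $r_\beta$ satisfy (2.4) and (2.5). In particular $a$ is slowly varying, with constant $C_0$.

Let $V$ be a remainder from Lemma 5(a). For every functional $z^*$ of norm one, $z^*V\in C\,\mathcal U$. So for **all** $j,x$,
$$|V_j|_{j,x}\le C\omega_j(x)/a(j,x).\tag{2.11}$$

**Step 2: bands.** Put
$$\tau_j=\sum_{k=j_0}^j\sum_za(k,z)\vartheta_{k,z},$$
so that $\tau_j=0$ for $j<j_0$. For $j\ge j_0$ we have
$$C_0^{-1}a(j,x)\le\Delta\tau_j(x)\le|\Delta\tau_j|_{j,x}\le C_0a(j,x).$$
Since $a\le1$, a geometric series gives $[\tau_j]^\beta_{j,x}\le C_0$ for $1\le|\beta|\le m+1$.

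Choose $\chi\in C_c^\infty(-1,1)$ whose integer translates sum to $1$, and $\tilde\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For $i\in\mathbb Z$, put $\chi^i_j=\chi(\tau_j/\eta-i)$, and define $\tilde\chi^i_j$ likewise. We have
$$\chi^i_j-\chi^i_{j-1}=\frac{\Delta\tau_j}{\eta}\int_0^1\chi'\Big(\frac{\tau_{j-1}+t\Delta\tau_j}{\eta}-i\Big)\,dt.$$
The chain rule therefore gives $|\chi^i_j|_{j,x}\le C$ and $|\chi^i_j-\chi^i_{j-1}|_{j,x}\le Ca(j,x)$. The same bounds hold for $\tilde\chi^i$.

Only boundedly many $i$ contribute at each $(j,x)$. So by (2.2) and (2.11), whenever the $V^i$ are remainders of chains of norm at most $C$,
$$\|\chi^iV^i\|_\omega\le C,\qquad\Big\|\sum_i\tilde\chi^iV^i\Big\|_\omega\le C.\tag{2.12}$$

Let $G$ be the chain to be lifted, and put $G^i=\chi^i\mathcal RG$. Define two regions with top $j_0$:
$$\mathcal S_i'=\{(j,x)\in\mathcal T:\tau_j(x)\le(i+2)\eta\},\qquad \mathcal S_i=\{(j,x)\in\mathcal S_i':\tau_{j-1}(x)\le(i-1)\eta\}.$$
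On $\mathcal S_i$, the function $G^i_{j-1}$ vanishes in a neighborhood of $x$. Hence $|G^i_j|_{j,x}\le C\omega_j(x)$ there.

Fix $i$. The set $I_x=\{j:(j,x)\in\mathcal S_i'\setminus\mathcal S_i\}$ is an interval, and $\sum_{j\in I_x}\Delta\tau_j(x)\le3\eta$. By the choice of $\eta$,
$$\sum_{j\in I_x}\frac{\omega_j(x)}{r(j,x)}\le\frac{\lambda_{D+1}}D.\tag{2.13}$$

**Step 3: each band has at most $D$ layers.** List $\mathcal M$ as $\beta_1\prec\dots\prec\beta_D$. On $\mathcal S_i'\setminus\mathcal S_i$ put $t_l=r^{-1}\sum_{l'\ge l}r_{\beta_{l'}}$, so that $t_1=1$ and $t_{D+1}=0$. We claim that for $j-1,j\in I_x$,
$$t_l(j,x)\le t_l(j-1,x)+D\,\omega_j(x)/r(j,x).\tag{2.14}$$

Write $u_j=\sum_{\beta\succeq\beta_l}r_\beta(j,x)$, $v_j=r(j,x)-u_j$ and $d=|\beta_l|$. Since $\prec$ refines degree, (2.5) gives
$$u_j\le2^{-d}u_{j-1}+D\omega_j(x),\qquad v_j\ge2^{-d}v_{j-1}-D\omega_j(x).$$
With $t=t_l(j-1,x)$ we have $(1-t)u_{j-1}=tv_{j-1}$. Hence $(1-t)u_j-tv_j\le D\omega_j(x)$, which is (2.14).

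Define the *label* of $(j,x)$ to be the largest $l$ such that $t_l(k,x)>\lambda_l$ for all $k\in I_x$ with $k\le j$. The label does not increase with $j$. So the sets $\mathcal S^l=\mathcal S_i\cup\{\text{label}\ge l\}$ are regions with top $j_0$, and
$$\mathcal S_i=\mathcal S^{D+1}\subset\dots\subset\mathcal S^1=\mathcal S'_i.$$

At a point with label $l$ we have $t_l>\lambda_l$. We also have $t_{l+1}\le2\lambda_{l+1}$, by (2.13) and (2.14). Put $\alpha=\beta_l$ and $\gamma=\lambda_{l+1}/\lambda_l$. On $\mathcal S^l\setminus\mathcal S^{l+1}$ we obtain
$$r_\alpha\ge\frac{\lambda_l}2r,\qquad\sum_{\beta\succ\alpha}r_\beta\le4\gamma r_\alpha,\qquad\sum_{j:\,(j,x)\text{ has label }l}\frac{\omega_j(x)}{r_\alpha(j,x)}\le2\gamma.\tag{2.15}$$
If this layer is nonempty, then $r_\alpha>\omega_j$ on it. By the definition of $\mathcal U$, this forces $\alpha\notin\mathcal A$.

**Step 4: a new pivot.** Let $\mathcal T'$ be a nonempty piece of $\mathcal S^l$, with top $k$, that is disjoint from $\mathcal S^{l+1}$. Pick $(k,x_1)\in\mathcal T'$ and $U\in\mathcal U$ with $[U_k]^\alpha_{k,x_1}\ge0.9\,r_\alpha(k,x_1)$. Put
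$$\kappa(j,x)=[U_j]^\alpha_{j,x}/r_\alpha(j,x)\le1.$$

Let $(k,x)\in\mathcal T'$. By (2.4) and (2.15), moving from $x_1$ to $x$ changes the numerator and the denominator by at most $C_0\gamma\,r_\alpha(k,x_1)$. Since $\gamma$ is small, $\kappa(k,x)\ge0.7$. For $j>k$, (2.5) gives
$$\kappa(j,x)\ge\kappa(j-1,x)-2\omega_j(x)/r_\alpha(j,x).$$
So $\kappa\ge0.7-4\gamma\ge1/2$ throughout $\mathcal T'$.

By (2.3) and (2.13), $|U_j|_{j,x}\le2r(j,x)$ on $\mathcal T'$. Together with (2.15), this shows that $(U,\alpha)$ satisfies (2.6) on $\mathcal T'$ with parameters $(8/\lambda_l,8\gamma)$. Adjoining it to the old system gives a $(K_l,\nu_{s+1}(K_l))$-system of length $s+1$. By induction, $\mathcal T'$ is $C$-liftable.

Now apply Lemma 6 to $\mathcal S^{l+1}\subset\mathcal S^l$ for $l=D,\dots,1$. Start with $G^i$, and each time apply the lemma to the error left by the previous step. Adding the resulting lifts gives a chain $H^i$ starting at $j_0$ with
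$$\|H^i\|_\omega\le C,\qquad qH^i_j\equiv G^i_j\ \text{ on }\mathcal S_i'.$$

**Step 5: assembling the bands.** Put $H'=\sum_i\tilde\chi^i\,\mathcal RH^i$. By (2.12), $\|H'\|_\omega\le C$.

Fix $(j,x)\in\mathcal T$ and write $\Pi=\Pi_{j,x}\mathcal J_x$. Only indices with $|\tau_j(x)/\eta-i|<2$ contribute at $(j,x)$. For these, $(j,x)\in\mathcal S_i'$, so
$$q(\mathcal RH^i)_j\equiv\Pi\,qH^i_j\equiv\Pi G^i_j.$$
If $\mathcal J_xG^i_j\ne0$, then $\tilde\chi^i_j=1$ in a neighborhood of $x$. Therefore
$$qH'_j\equiv\sum_i\Pi G^i_j=\Pi(\mathcal RG)_j\equiv(\mathcal RG)_j.$$
The last step uses Lemma 5(a) and $\Pi^2=\Pi$.

Add to $H'$ the exact lift of $G-\mathcal RG$ from Lemma 5(b). Derivatives of order $m+1$ are controlled by (2.3), so the sum is the required chain. ∎

## 3. Proof of Theorem 3

**The weight.** Suppose first that $F\ne0$ is supported in $B(0,2)$. Fix $p_0$ with $\max(1,n/m)<p_0<p$. Let $M$ be the Hardy–Littlewood maximal operator, and put $g=\|\nabla^mF\|$ and $\rho=(M(g^{p_0}))^{1/p_0}$. Then $\|\rho\|_p\le C\|F\|_X$. Define
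$$\omega_j(x)=\delta_j^m\sup_{t\ge\delta_j}\Big(\frac1{|B(x,t)|}\int_{B(x,t)}g^{p_0}\Big)^{1/p_0},\qquad e(x)=\|qF(x)\|+\omega_J(x).$$
These weights satisfy (2.1). They also satisfy $\omega_j\le\delta_j^m\rho$ and $\omega_j\le2^{-(m-n/p_0)}\omega_{j-1}$.

Let $F_j$ be the mollification of $F$ at scale $\delta_j$, using a kernel supported in $B(0,1)$ that reproduces polynomials of degree less than $m$. Applying (1.1) on $B(x,2\delta_j)$ gives
$$|\Delta F_j|_{j,x}+\|F_j(x)-F(x)\|+\delta_j^m\|\nabla^mF_j(x)\|\le C\omega_j(x).\tag{3.1}$$
For $\Delta F_0=F_0$ we use instead that $F_0$ is supported in $B(0,3)$, where $\sup\|F\|\le C\|g\|_{p_0}\le C\omega_0$.

Theorem 4, applied to $(qF_j)$, gives a chain $H$ with $\|H\|_\omega\le C$ and $|q(F_j-H_j)|_{j,x}\le C\omega_j(x)$. The weights decay geometrically, so
$$\|H_k(x)\|\le Ce(x)+C\sum_{j>k}\omega_j(x)\le C\big(\|qF(x)\|+\omega_k(x)\big).\tag{3.2}$$

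**The function $F'$.** Let $E_j=\{x:\|qF(x)\|\le\omega_j(x)\}$ for $j<J$, and $E_J=\emptyset$. These sets decrease with $j$. The *stopping cubes* are the maximal dyadic cubes $Q$, of side $\delta_j\le1$, with $3Q\cap E_j=\emptyset$. They tile $\mathbb R^n$.

Touching stopping cubes differ by at most one level. Otherwise the triple of the parent of the smaller cube would lie in the triple of the larger, contradicting maximality. So there is a Whitney partition of unity $\theta_Q$, with $\theta_Q$ supported in $\frac98Q$.

For a stopping cube $Q$ of side $\delta_j$, take the Taylor polynomial of $F_j-H_j$ of degree $m$ at the center of $Q$. Replace each coefficient by a nearest point of $Y$, and call the result $P_Q$. By Taylor's theorem and the computation (2.3), $|P_Q-(F_j-H_j)|_{j,x}\le C\omega_j(x)$ on $3Q$. Hence the $Y$-valued function $F'=\sum\theta_QP_Q$ satisfies
$$|F'-(F_j-H_j)|_{j,x}\le C\omega_j(x)\qquad(x\in Q,\ \delta_Q=\delta_j).\tag{3.3}$$
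For such $x$, either $j=J$ or $\omega_j(x)<\|qF(x)\|$. So (3.1)–(3.3) give
$$\|F'(x)-F(x)\|\le C\big(\|qF(x)\|+\omega_J(x)\big).\tag{3.4}$$

**The seminorm of $F'$.** Consider dyadic cubes $R$, of side $\delta_k\le1$, that contain a stopping cube. Call $R$ *porous* if it contains a stopping cube $Q(R)$ of side at least $\gamma\delta_k$, where $\gamma$ is a small constant.

Suppose $R$ is not porous. By maximality of the stopping cubes, each point of $R$ is within $4\gamma\delta_k$ of $E_k$. By (3.2), $\|H_k\|\le C\omega_k$ on $E_k$. So for $x\in R$, the polynomial $P=\mathcal J_xH_k$ satisfies
$$\sup_R\|P\|\le C\omega_k(x)+C\gamma\sup_R\|P\|.$$
For small $\gamma$ this yields $|H_k|_{k,x}\le C\omega_k(x)$ on $R$.

Now let $x$ lie in a stopping cube of side $\delta_j$. To estimate $\nabla^mH_j(x)$, start at the level of the smallest nonporous ancestor, or at level $-1$ if there is none, and add the later increments. With (3.1) and (3.3), this gives
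$$\|\nabla^mF'\|\le C\rho+C\sum_{R\text{ porous}}(\inf_R\rho)\,\mathbf 1_R.$$
Each stopping cube is $Q(R)$ for boundedly many $R$. So for $h\ge0$,
$$\sum_{R\text{ porous}}(\inf_R\rho)\int_Rh\le C\sum_R\int_{Q(R)}\rho\,Mh\le C\|\rho\|_p\|h\|_{p'}.$$
By duality, $\|F'\|_X\le C\|F\|_X$.

Let $J\to\infty$. Since $\omega_J\to0$ uniformly, (3.4) and compactness prove the theorem for this $F$.

**General $F$.** Let $P$ be the polynomial in (1.1) for $B(0,2)$ and exponent $p$. The coefficients of $qP$ span a space of dimension at most $D$. Lift an Auerbach basis of this space to $Z$, and extend its dual functionals by Hahn–Banach. This gives a linear map $S:\bar Z\to Z$ with $\|S\|\le D$ and $qSqP=qP$.

Put $A=I-Sq$, so that $AP$ is $Y$-valued. Let $F^0=\zeta A(F-P)$, where $\zeta$ is a cutoff supported in $B(0,2)$ and equal to $1$ on $B(0,1)$. Then $\|F^0\|_X\le C\|F\|_X$. On $B(0,1)$,
$$F=SqF+AP+F^0,\qquad\|qF^0\|\le C\|qF\|.$$
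So $AP+(F^0)'$ satisfies the conclusion, with the pointwise bound valid on $B(0,1)$. By scaling, we get the same on $B(0,t)$ for every $t$. Let $t\to\infty$ and use compactness. ∎

## 4. From subspaces to linear maps

**Lemma 8.** Let $\Lambda:\mathbb R^a\times\mathbb R^b\to\mathbb R^L$ be linear and let $\lambda>0$. Suppose that for all $Y\subset Z$, $v\in Y^a$ and $u\in Z^b$, there is $u'\in Y^b$ with
$$\|\Lambda(v,u')\|_{\ell^p(Z)}\le\lambda\|\Lambda(v,u)\|_{\ell^p(Z)}.$$
Then from $\Lambda$ and $\lambda$ one can compute, in $C(a+b+L)^C$ operations, a matrix $S$ such that
$$\|\Lambda(v,Sv)\|_p\le6\lambda\|\Lambda(v,u)\|_p\quad\text{for all }v\in\mathbb R^a,\ u\in\mathbb R^b.$$

*Proof.* We may assume that $\Lambda$ is injective. To see this, keep a maximal independent set of $u$-columns, and extend it by $v$-columns to a basis of the column space. The resulting submatrix $\Lambda'$ satisfies $\Lambda(v,u)=\Lambda'(A_1v,A_2u+A_3v)$ for some matrices $A_i$, and it inherits the hypothesis. A solution $S'$ for $\Lambda'$ gives the solution $S'A_1-A_3$ for $\Lambda$, padded with zeros.

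Let $\mathcal H$ be the affine space of $L\times L$ matrices $H$ for which there is an $S$ with $H\Lambda(v,u)=\Lambda(v,Sv)$ for all $v,u$. Write $|H|$ for the entrywise absolute value, and $\|H\|_r$ for the norm of $|H|$ on $\ell^p$. It suffices to compute $H\in\mathcal H$ with $\|H\|_r\le6\lambda$, since $S$ is then found by linear algebra.

**Existence.** Fix $w\in(0,\infty)^L$. Let $Z$ be the dual of $\mathbb R^{a+b}$, which is spanned by the rows $\Lambda_l$. Give it the norm
$$\|z\|=\min\Big\{\sum_l|h_l|w_l:\ z=\sum_lh_l\Lambda_l\Big\}.$$
Let $v$ and $u$ be the tuples of coordinate functionals, and let $Y$ be the span of the entries of $v$. Then $\|\Lambda(v,u)\|_{\ell^p(Z)}\le\|w\|_p$.

The hypothesis gives $u'=Sv$ for some matrix $S$. Expanding each entry of $\Lambda(v,Sv)$ optimally in the rows $\Lambda_l$ gives $H\in\mathcal H$ with $\||H|w\|_p\le\lambda\|w\|_p$.

For probability vectors $t$, consider
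$$\Phi(H,t)=\sum_k\Big(\sum_l|H_{kl}|\,t_l^{1/p}\Big)^p.$$
It is convex in $H$, and continuous and concave in $t$. Letting $w$ decrease to $t^{1/p}$ shows that $\inf_H\Phi(H,t)\le\lambda^p$ for each $t$. By the minimax theorem for a compact simplex [Fan], $\inf_H\max_t\Phi\le\lambda^p$. So some $H_*\in\mathcal H$ has $\|H_*\|_r\le2\lambda$.

**Estimating $\|H\|_r$.** We use Boyd's iteration [Bo]. Let $A=|H|$, $\kappa=\|H\|_r>0$, and
$$\Psi(w)=\big(A^{\mathsf T}(Aw)^{p-1}\big)^{1/(p-1)},$$
with powers taken entrywise. On nonnegative vectors, $\Psi$ is monotone and homogeneous of degree one. A nonnegative unit maximizer $w_*$ of $\|Aw\|_p$ satisfies $\Psi(w_*)=\kappa^{p'}w_*$.

Hence $w_k=\Psi^k(1,\dots,1)$ satisfies $\|w_k\|_p\ge\kappa^{kp'}$. Since $\|w_0\|_p\le L$, some $k\le\log_2L$ has $\|w_{k+1}\|_p\ge\frac12\kappa^{p'}\|w_k\|_p$. Also $\|w_{k+1}\|_p\le\kappa^{1/(p-1)}\|Aw_k\|_p$, so $\|Aw_k\|_p\ge\frac12\kappa\|w_k\|_p$.

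Taking the best of these iterates, we compute a unit vector $w\ge0$ with $\||H|w\|_p\ge\frac12\|H\|_r$.

**Finding $H$.** We use the relaxation method [MS], with the Hilbert–Schmidt inner product. Start at the orthogonal projection of $0$ onto $\mathcal H$. Its distance from $H_*$ is at most $2\lambda L$.

Given $H$, compute $w$ as above. If $\||H|w\|_p\le3\lambda$, stop; then $\|H\|_r\le6\lambda$. Otherwise let $y\ge0$ be the unit vector of $\ell^{p'}$ that norms $|H|w$, and put $G_{kl}=\operatorname{sgn}(H_{kl})y_kw_l$. Then $\langle G,H-H_*\rangle\ge\lambda$ and $\|G\|_{HS}\le L$.

Replace $H$ by the projection of $H-\lambda L^{-2}G$ onto $\mathcal H$. This lowers $\|H-H_*\|_{HS}^2$ by at least $\lambda^2L^{-2}$. So the process stops within $4L^4$ steps. ∎

## 5. Splitting the problem

Let $\mathcal N\subset\mathbb R^n$ be a finite set with at least two points, and put $d(y)=\operatorname{dist}(y,\mathcal N)$. We cover $\mathbb R^n$ by $O(\#\mathcal N)$ cells.

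**Halos.** For nonempty $S\subset\mathcal N$, let $r_S=\operatorname{diam}S$ and $R_S=\operatorname{dist}(S,\mathcal N\setminus S)\in(0,\infty]$. Call $S$ a *cluster* if $R_S\ge10^3n\,r_S$, and fix $x_S\in S$. The *halo* and the *core* of $S$ are, respectively,
$$U_S=\{2r_S<|y-x_S|<R_S/4\}\qquad\text{and}\qquad\{8r_S\le|y-x_S|\le R_S/16\}.$$
If $S$ is a single point, we add $x_S$ to $U_S$. For $y\in U_S$, the triangle inequality gives $S=\mathcal N\cap B(y,3d(y))$. So the halos are disjoint.

**Cubes.** The *Whitney cubes* are the maximal dyadic cubes with $\operatorname{dist}(Q,\mathcal N)\ge100\delta_Q$. On such a cube, $100\delta_Q\le d\le202\delta_Q$. Let $\mathcal L$ be the set of Whitney cubes contained in no core. For $Q\in\mathcal L$, let $U_Q$ be the interior of $20Q$.

For $Q\in\mathcal L$ with center $x_Q$, the set $\mathcal N\cap B(x_Q,10^5n\delta_Q)$ has diameter at least $\delta_Q$. Otherwise it would be a cluster whose core contains $Q$.

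By the well-separated pair decomposition [CK], there are $C\#\mathcal N$ pairs $(x_k,x_k')$ such that any distinct $x,x'\in\mathcal N$ satisfy $|x-x_k|+|x'-x_k'|\le|x-x'|/10$ for some $k$. Each pair accounts for boundedly many $Q\in\mathcal L$. Hence $\#\mathcal L\le C\#\mathcal N$.

A Whitney cube through a point with $|y-x_S|=4r_S>0$, or with $|y-x_S|=R_S/8<\infty$, lies in $U_S$ and belongs to $\mathcal L$. So there are at most $\#\mathcal L$ clusters.

**Cells.** The *cells* $U_i$ are the sets $U_S$ and $U_Q$. They have bounded overlap. Each is a union of at most $2n$ axis-parallel boxes disjoint from $\mathcal N$, and at most one further point.

Using dilates of a fixed $C^m$ spline, choose nonnegative cutoffs as follows:

- $\tilde\theta_Q$ equals $1$ on $Q$ and is supported in $2Q$;
- $\tilde\theta_S$ equals $1$ on the core of $S$ and is supported in $\{4r_S\le|y-x_S|\le R_S/8\}$.

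Put $\theta_i=\tilde\theta_i/\sum_l\tilde\theta_l$. If $Q\in\mathcal L$ and $\operatorname{supp}\theta_i$ meets $2Q$, then $2Q\subset U_i$ and $|\nabla^k\theta_i|\le C\delta_Q^{-k}$ on $2Q$.

**Portals.** Let $(E,\mu)$ be given. For each $Q\in\mathcal L$, place in $\frac12Q$ a grid of $(m+1)^n$ points with spacing $\delta_Q/(4m)$, shifted so that it avoids $E$. Let $\Omega$ be the union of these grids, and call its points *portals*. Distinct portals $y,y'$ satisfy $|y-y'|\ge c\,d(y)$.

Put $\Omega_i=\Omega\cap U_i$ and $E_i=(E\cup\Omega)\cap U_i$, with weight $\infty$ at the portals. For $f\in\mathbb R^E$ and $u\in\mathbb R^\Omega$, write $(f,u)$ for the resulting data on $E_i$.

All these objects can be found by brute force in $C\,\#E\,(\#\mathcal N)^C$ operations. Indeed, each cluster has the form $\mathcal N\cap B(x,|x-x'|)$ with $x,x'\in\mathcal N$, and each cube of $\mathcal L$ is one of boundedly many attached to a pair of points.

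**Lemma 9.**

(a) For $F\in X$ and $f\in\mathbb R^E$,
$$\|(f,F|_\Omega)\|_{E_i}^p\le C\int_{U_i}|\nabla^mF|^p+\sum_{x\in E\cap U_i}\mu(x)|F(x)-f(x)|^p.$$

(b) Suppose $u\in Z^\Omega$, and $F_i$ are $Z$-valued functions with $F_i=u$ on $\Omega_i$. Then $F=\sum\theta_iF_i$ equals $u$ on $\Omega$, and $\|F\|_X^p\le C\sum_i\|F_i\|_X^p$.

*Proof.* (a) Each boundary component of $U_i$ borders a connected cubical shell of fixed shape inside $U_i$. On that shell, subtract a polynomial using Poincaré's inequality, extend across the boundary by Stein's theorem, cut off, and add the polynomial back. This extends $F|_{U_i}$ to $\mathbb R^n$ with seminorm at most $C\|\nabla^mF\|_{L^p(U_i)}$.

(b) Away from the cubes $2Q$, $Q\in\mathcal L$, the function $F$ is locally equal to a single $F_S$. On $2Q$, write $F=F_Q+\sum_i\theta_i(F_i-F_Q)$. Each difference that occurs vanishes on the grid in $Q$. Apply (1.1) with $P=0$ and the Leibniz rule, and sum over $Q$. ∎

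A *$K$-solution* for a weighted set $E$ is a pair of linear maps $T:\mathbb R^E\to X$ and $\Xi:\mathbb R^E\to\mathbb R^L$ such that
$$\mathcal E(Tf,f)\le K\|f\|_E,\qquad K^{-1}\|f\|_E\le\|\Xi f\|_p\le K\|f\|_E.$$

**Lemma 10.** We have $\#\Omega_i\le C$. In $C$ operations one can compute a $C$-solution for $\Omega_i$ with $L\le C$, such that the derivatives of $Tf$ of order at most $m$ at any point can be evaluated in $C$ operations. If $\mathcal N=E$, the same holds for $E_i$.

*Proof.* A *group at scale $\delta$* is a $c\delta$-separated set of diameter at most $C\delta$ that contains a full portal grid of spacing comparable to $\delta$.

For a cube cell, $\Omega_i$ is one group. In a halo, each portal belongs to a Whitney cube not contained in the core. It therefore lies in the inner zone $|y-x_S|\le9r_S$ or the outer zone $|y-x_S|\ge R_S/17$. So $\Omega_i$ consists of a group at scale $r_S$ if $r_S>0$, and a group at scale $R_S$ if $R_S<\infty$. When $\mathcal N=E$, we have $E_i=\Omega_i$ unless the cell is the halo of a single point. That point then joins the outer group.

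**One group.** Let $P$ be the polynomial of degree less than $m$ that interpolates $f$ on a fixed unisolvent subset of the grid. For $x$ in the group, use the functional
$$\min(\mu(x),\delta^{n-mp})^{1/p}\,(f(x)-P(x)).$$
By (1.1), each of these is at most $C\mathcal E(F,f)$ in absolute value, for every $F$. Let $Tf$ be $P$ plus bumps of radius $c\delta$ that correct the values at the points where $\mu(x)\ge\delta^{n-mp}$. Then $\mathcal E(Tf,f)\le C\|\Xi f\|_p$.

**Two groups.** Write $r=r_S$, $R=R_S$ and $e_\alpha=m-n/p-|\alpha|$. Expand the difference of the polynomials of the two groups as
$$P^{\rm in}-P^{\rm out}=\sum_{|\alpha|<m}c_\alpha(y-x_S)^\alpha.$$
Let $\kappa_\alpha$ be $R^{-e_\alpha}$, $r^{-e_\alpha}$ or $(\log(R/r))^{-1/p'}$, according as $e_\alpha$ is positive, negative or zero. Use the functionals of both groups, together with the $\kappa_\alpha c_\alpha$.

Suppose $F$ interpolates the data. Let $A_k=\{2^kr\le|y-x_S|\le2^{k+2}r\}$. Comparing Poincaré polynomials on consecutive shells gives
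$$|c_\alpha|\le C(r^{e_\alpha}+R^{e_\alpha})\|F\|_X+C\sum_{0\le k\le\log_2(R/r)}(2^kr)^{e_\alpha}\|\nabla^mF\|_{L^p(A_k)}.$$
By Hölder's inequality, $\kappa_\alpha|c_\alpha|\le C\|F\|_X$.

Conversely, choose $\zeta_\alpha$ equal to $1$ on the inner zone and $0$ on the outer zone. If $e_\alpha>0$, take a cutoff at scale $R$. If $e_\alpha<0$, take one at scale $r$. If $e_\alpha=0$, take a fixed spline cutoff of the variable
$$\frac{\log(|y-x_S|_2/r')}{\log(R'/r')},\qquad r'=9\sqrt n\,r,\quad R'=R/17.$$
In each case, direct differentiation gives $\|\zeta_\alpha(y-x_S)^\alpha\|_X\le C\kappa_\alpha$. Let $Tf$ be $P^{\rm out}+\sum_\alpha c_\alpha\zeta_\alpha(y-x_S)^\alpha$ plus the bumps of both groups. Again $\mathcal E(Tf,f)\le C\|\Xi f\|_p$. ∎

## 6. Proof of Theorem 1

A *linear circuit* is a list of instructions, each forming a linear combination of two earlier values. Its size counts inputs, instructions and outputs.

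We use two routines from [FIL2, Chapter 2]. Given a matrix $A$ with $L$ rows and boundedly many columns, each takes $O(L)$ operations.

- *Compress Norms* gives a matrix $A'$ with boundedly many rows such that $c\|Au\|_p\le\|A'u\|_p\le C\|Au\|_p$ for all $u$.
- *Optimize via Matrix* gives a matrix $B$ such that $\|y+ABy\|_p\le C\|y+Au\|_p$ for all $y,u$.

**Proposition 11.** In the setting of Section 5, suppose we have $K$-solutions $(T_i,\Xi_i)$ for the sets $E_i$, with $\Xi_i$ given by a circuit of size $s_i$. In $C\sum_is_i+C(\#\mathcal N)^C$ operations we can build a circuit for a linear map $f\mapsto u(f)\in\mathbb R^\Omega$ such that
$$Tf=\sum_i\theta_i\,T_i(f,u(f)),\qquad\Xi f=\big(\Xi_i(f,u(f))\big)_i$$
is a $C_K$-solution for $E$.

*Proof.* By Lemma 9(b) and convexity, any choice of $u(f)$ gives
$$\|f\|_E^p\le\mathcal E(Tf,f)^p\le C_K\sum_i\|(f,u(f))\|_{E_i}^p.$$
By Lemma 9(a), $\inf_u\sum_i\|(f,u)\|_{E_i}^p\le C\|f\|_E^p$. So it suffices to attain this infimum linearly, up to a factor $C_K$.

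**Reduction to a small problem.** On $\mathbb R^{\Omega_i}$, define the seminorms
$$\pi_i(u)=\|u\|_{\Omega_i},\qquad\sigma_i(u)=\|(0,u)\|_{E_i}.$$
Note that $\pi_i(u)\le\|(f,u)\|_{E_i}$ for every $f$. In particular $\pi_i\le\sigma_i$.

Compute the matrix $\Xi_i(0,\cdot)$ by running the circuit boundedly many times. *Optimize via Matrix* then gives a linear map $v_i(f)$, with a circuit of size $Cs_i$, that minimizes $\|(f,\cdot)\|_{E_i}$ up to a factor $C_K$. By the triangle inequality,
$$\|(f,u)\|_{E_i}\approx_K\|(f,v_i(f))\|_{E_i}+\pi_i(u)+\sigma_i(u-v_i(f)).\tag{6.1}$$
Lemma 10 and *Compress Norms* give a matrix $\Lambda$, with boundedly many rows for each $i$, such that
$$\|\Lambda(v,u)\|_p^p\approx_K\sum_i\big(\pi_i(u)^p+\sigma_i(u-v_i)^p\big).\tag{6.2}$$
Here $u\in\mathbb R^\Omega$, and $v=(v_i)$ ranges over $\prod_i\mathbb R^{\Omega_i}$. All dimensions are $O(\#\mathcal N)$.

We show that $\Lambda$ satisfies the hypothesis of Lemma 8 with $\lambda=C_K$. By (6.1), the map $u(f)=Sv(f)$ then has the required property.

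**Checking the hypothesis.** For $Z$-valued $w$, put $\sigma_i(w)=\sup_{\|z^*\|\le1}\sigma_i(z^*w)$, and define $\pi_i(w)$ likewise. Each $i$ contributes boundedly many rows, so (6.2) remains true for $Z$-valued arguments.

Take an Auerbach basis for $\sigma_i$ modulo its kernel, and complete it by a basis of the kernel. In this basis $(w_k)$, a $Z$-valued $w$ is written as $\sum_kw_kz_k$. Each $z_k$ lies in the span of the values of $w$, and $\sigma_i(w_k)\|z_k\|\le\sigma_i(w)$. Extending each $w_k$ optimally therefore extends $w$ at a cost of at most $C\sigma_i(w)$. The same argument applies to $\pi_i$.

Let $v$ be $Y$-valued and $u$ be $Z$-valued, and let $\Sigma$ be the right side of (6.2). The preceding paragraph gives $Z$-valued functions $G_i$ with $G_i=u-v_i$ on $\Omega_i$ and
$$\|G_i\|_X^p+\sum_{x\in E\cap U_i}\mu(x)\|G_i(x)\|^p\le C\sigma_i(u-v_i)^p.$$
It also gives $Y$-valued functions $V_i$ with $V_i=v_i$ on $\Omega_i$ and
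$$\|V_i\|_X\le C\pi_i(v_i)\le C\big(\pi_i(u)+\sigma_i(u-v_i)\big).$$
By Lemma 9(b), the function $F=\sum\theta_i(V_i+G_i)$ equals $u$ on $\Omega$, and
$$\|F\|_X^p+\sum_{x\in E}\mu(x)\operatorname{dist}(F(x),Y)^p\le C\Sigma.$$

Let $F'$ be given by Theorem 3, and put $u'=F'|_\Omega$. This is $Y$-valued. For each $i$, apply Lemma 9(a) to $z^*(F'-F)$ with $f=0$, and take the supremum over $z^*$. Summing over $i$ gives $\sum_i\sigma_i(u'-u)^p\le C\Sigma$. Since $\pi_i\le\sigma_i$, (6.2) yields
$$\|\Lambda(v,u')\|_{\ell^p(Z)}\le C_K\|\Lambda(v,u)\|_{\ell^p(Z)}.\qquad∎$$

**The recursion.** Let $R=\max(\lceil N^{c\varepsilon}\rceil,C_1)$, where $c$ is a small constant and $C_1$ a large integer. We build a tree of weighted sets with root $E$. Consider a node $E'$ with $N'$ points.

If $N'\le R^n$, split it using $\mathcal N=E'$. Its children $E'_i$ are leaves, and Lemma 10 solves them.

If $N'>R^n$, sort each coordinate of the points and mark every $\lceil N'/R\rceil$-th value. Let $\mathcal N$ be the product of the $n$ sets of marked values, so that $\#\mathcal N\le R^n$. A box disjoint from $\mathcal N$ has a side containing no marked value. It therefore contains at most $N'/R$ points of $E'$. For $C_1$ large this forces $\#\mathcal N\ge2$, and the children satisfy
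$$\#E_i'\le2nN'/R+C\le N'/\sqrt R,\qquad\sum_i\#E_i'\le CN'.$$

So the tree has depth at most $C_\varepsilon$, and the sizes of all its nodes sum to at most $C_\varepsilon N$.

Apply Proposition 11 from the leaves upward. Since the depth is bounded, we obtain a $C_\varepsilon$-solution for $E$ with at most $C_\varepsilon N$ functionals $\xi_l$. The values of $\lambda$ passed to Lemma 8 are constants fixed in advance. The total work and the circuit size are at most
$$C_\varepsilon N(\log N+R^C)\le C_\varepsilon N^{1+\varepsilon},$$
once $c$ is small. Let the $u_l(f)$ be the portal values at all the nodes. This proves properties 1–3.

**Queries.** At each internal node, the faces of the cells divide each coordinate axis into $O(R^n)$ intervals and points. For each product of these, tabulate the boundedly many cells that contain it. This fits within the same work bound.

Given $x$, we find the cells containing it by $n$ binary searches, and descend to the corresponding children. We visit at most $C_\varepsilon$ nodes. The Leibniz rule and the formulas of Lemma 10 then express $\partial^\alpha Tf(x)$ through at most $C_\varepsilon$ data values and portal values. This proves property 4. ∎

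## 7. Proof of Theorem 2

For finite $E$, use Theorem 1 with $\varepsilon=1$ and $\mu\equiv\infty$. Sets with at most one point are trivial.

For general $E$, choose finite sets $E_1\subset E_2\subset\cdots$ whose union is dense in $E$. Choose $E_1$ so that every polynomial of degree less than $m$ vanishing on $E_1$ vanishes on $E$. Let $T_k$ be the operator for $E_k$.

As in Section 1, we may subtract polynomials vanishing on $E_1$, linearly, so that for each $f\in X|_E$ the sequence $T_k(f|_{E_k})$ is precompact for locally uniform convergence. Let $Tf$ be its limit along a fixed free ultrafilter. Then $T$ is linear, $Tf=f$ on $E$ by continuity, and $\|T\|\le C$ by lower semicontinuity.

For $W^{m,p}$, fix for each $z\in\mathbb Z^n$ a translate of one grid, lying in $B(z,4)\setminus B(z,2)$. Let $f_z$ equal $f$ on $E\cap B(z,1)$ and $0$ on the grid. Let $T_z$ be the homogeneous extension operator for the union of these two sets.

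If $F\in W^{m,p}$ extends $f$, then a cutoff of $F$ extends $f_z$. By (1.1),
$$\|T_zf_z\|_{W^{m,p}(B(z,4))}\le C\|T_zf_z\|_X\le C\|F\|_{W^{m,p}(B(z,2))}.$$
Summing $p$-th powers shows that $f\mapsto\sum_z\vartheta(\cdot-z)\,T_zf_z$ is the required operator. ∎
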